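\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nr}{nr}\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbf X}\newcommand{\Y}{\mathbf Y}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}\newcommand{\PD}{PD^\times}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Quantum variance on cubic division algebras}
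\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cubic division algebra over $\Q$ defines a compact quotient of
$\SL_3(\R)/\SO(3)$. We prove an asymptotic formula, with a power
saving, for the harmonically weighted quantum variance of this
manifold in the eigenvalue aspect. Both the order of magnitude and the
dependence on the direction of the spectral parameter are those
predicted by semiclassical heuristics. In the absence of a triple
product formula, we express the variance as the mean square of one
fixed cusp form on $G_2$ along a translated orbit of $\SL_3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $D$ be a central division algebra of degree three over $\Q$, let
$\cO$ be a maximal order, and let $\Gamma$ be its group of elements of
reduced norm one. Fix an isomorphism $D\otimes\R\cong M_3(\R)$, and put
\[
G=\SL_3(\R),\qquad K=\SO(3),\qquad \X=\Gamma\backslash G,\qquad \Y=\X/K .
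\]
Then $\Y$ is a compact locally symmetric five-manifold of rank two.
The Hecke operators split the orthogonal complement of the constants
in $L^2(\X)$ into a family $\cF$ of irreducible representations $\pi$
of $G$. Write $i\nu_\pi$ for the infinitesimal character of $\pi$. We
are interested in those $\pi$ for which $\nu_\pi$ lies in the open
chamber
\[
\cC=\{\nu\in\R^3:\ \nu_1>\nu_2>\nu_3,\ \nu_1+\nu_2+\nu_3=0\}.
\]
There are $\asymp T^5$ of them with $|\nu_\pi|\le T$. The minimal
$K$-type of such a $\pi$ has dimension one or three. In the first case
it is spanned by a Hecke--Maass form $\varphi$ on $\Y$, of Laplace
eigenvalue $\asymp1+|\nu_\pi|^2$. In the second it is spanned by the
components of a vector-valued form $\varphi$, said to have weight one.
In both cases we normalize $\mu_\pi=|\varphi|^2\,dx$ to be a
probability measure on $\Y$.

Silberman and Venkatesh \cite{SV} proved, without a rate, that these
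measures equidistribute along nondegenerate sequences of Hecke--Maass
forms. The \emph{quantum variance} problem asks for the size of the
fluctuations. Let $\Psi$ have mean zero. The heuristics of
Feingold--Peres \cite{FP}, applied to the action of the diagonal
subgroup, suggest that $|\mu_\pi(\Psi)|^2$ should on average be
inversely proportional to the density of states
\[
\Delta(\nu)=\prod_{i<j}(\nu_i-\nu_j).
\]
So $\mu_\pi(\Psi)$ should typically have size $T^{-3/2}$, and the sum
of $|\mu_\pi(\Psi)|^2$ over a large region of $\cC$ should be
proportional to the Euclidean area of that region.

We prove this prediction with the customary harmonic weights
\[
\iota_\pi=L^S(1,\pi,\Ad)>0,
\]
where $S$ is the set of primes at which $D$ ramifies. One knows that
$\iota_\pi\ll_\eps(1+|\nu_\pi|)^\eps$ \cite{Li}. Let $\mathcal V$ be
the linear span of the nonconstant Hecke--Maass forms on $\Y$.

\begin{theorem}\label{thm:main}
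There are $\delta>0$ and a positive semidefinite hermitian form $V$ on
$\mathcal V$ such that, for fixed $h\in C_c^\infty(\cC)$ and
$\Psi_1,\Psi_2\in\mathcal V$, and $T\to\infty$,
\begin{equation}\label{eq:main}
\sum_{\pi\in\cF}\iota_\pi\,h\Big(\frac{\nu_\pi}T\Big)\,
\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}
=T^2\,V(\Psi_1,\Psi_2)\int_\cC h(\nu)\,d\nu+O(T^{2-\delta}).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] If $\Psi_1,\Psi_2$ are Hecke--Maass forms, then
$V(\Psi_1,\Psi_2)=0$ unless $\Psi_2$ is a multiple of $\Psi_1$ or of
$\overline{\Psi_1}$.
\item[(ii)] One has $V(\Psi,\Psi)>0$ for infinitely many linearly
independent Hecke--Maass forms $\Psi$.
\end{enumerate}
\end{theorem}

The form $V$ is a Petersson inner product of exceptional theta lifts
to $G_2$. Dropping the forms of weight one, we obtain for the
Hecke--Maass forms $\varphi_j$ on $\Y$, and any compact
$\Omega\subset\cC$, the bound
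\begin{equation}\label{eq:upper}
\sum_{\nu_j\in T\Omega}\iota_j\,
\Big|\int_\Y\Psi|\varphi_j|^2\Big|^2\ll_{\Psi,\Omega}T^2 .
\end{equation}
This saves the full predicted factor $T^3$ over the number of terms.

On the modular surface, formulas like \eqref{eq:main} are due to
Luo--Sarnak \cite{LS}, Zhao \cite{Zh} and Sarnak--Zhao \cite{SZ}, whose
proofs use the cusp. Nelson \cite{N1,N3} treated compact quotients
attached to quaternion algebras. He converts the variance, by the theta
correspondence, into an inner product of $|\theta|^2$ with a translate
of a fixed function. He then evaluates it using the spectral
decomposition of $|\theta|^2$, which he established for this purpose in
\cite{N0}. In higher rank, Chatzakos, Darreye and Kaneko \cite{CDK}
studied degenerate Eisenstein series. We know of no published
asymptotic formula for the discrete spectrum.

One obstacle is that invariant trilinear forms on generic
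representations of $\GL_3$ are far from unique, so that
$|\mu_\pi(\Psi)|^2$ has no known expression as an $L$-value. Another is
that no classical theta kernel plays the role of the Shimizu lift. We
keep Nelson's plan, which is to prove an exact identity and then to
equidistribute a translate, but carry it out in an exceptional group:
\begin{enumerate}
\item We lift $\Psi$ to a cusp form $F$ on $G_2$, using the minimal
representation of a form of $E_6$.
\item The group $G_2$ contains $\SL_3$. We show that the mean square of
$F$ on the orbit of $\SL_3$, translated by a short root element $u_T$,
is exactly a variance sum over $\cF$.
\item We show by stationary phase that this sum localizes to
$|\nu_\pi|\asymp T$ and approximates $T^{-2}$ times the left side of
\eqref{eq:main}.
\item The translated orbits equidistribute, which gives an asymptotic
formula. The invariance of the limit under a further root subgroup of
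$G_2$ forces its density on $\cC$ to be constant.
\end{enumerate}

\begin{remark}
Some natural refinements are not proved here. We expect that
$V(\Psi,\Psi)$ equals $|L(1,\Psi)|^2$ times the classical variance of
$\Psi$ under the diagonal action, up to a constant and factors at $S$.
In particular it should be positive for every Hecke--Maass form. This
would follow from a Rallis inner product formula for the lift to $G_2$.
We also do not remove the weights $\iota_\pi$, approach the walls of
$\cC$, or separate the two minimal $K$-types in \eqref{eq:main}.
\end{remark}

\begin{remark}
The representation theory that we use is not new. The minimal
representation and its model come from \cite{KS,MS,KP,GS1}. The
see-saw formed by $G_2\times\PD$ and
$\SL_3\times(\SL_1(D)\times\SL_1(D))$ is studied locally, in the split
case, in \cite{BGS}; see also \cite{GG}. The expectation that the
minimal representation decomposes under $\SL_3^3$ into triple tensor
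products goes back to the varieties of Moore and Tachikawa \cite{MT}.
Ginzburg \cite{Gi} restricted an Eisenstein series from $G_2$ to
$\SL_3$ to represent the adjoint $L$-function.
\end{remark}

In \S\ref{sec:statements} we state the exact identity and its limit,
and in \S\ref{sec:sketch} we explain where they come from. The
archimedean analysis is in \S\ref{sec:local}, the automorphic input is
in \S\ref{sec:global}, and the proofs are completed in
\S\ref{sec:proofs}.

\section{Statements of main results}\label{sec:statements}

Extend each $\pi\in\cF$ to $\GL_3^+(\R)$ by letting the positive
scalars act trivially. For $\Phi\in C_c^\infty(\GL_3^+(\R))$ and
$s,T\in\R$, define the trace class operator
\[
Z_{\pi,T}(\Phi,s)=\int_{\GL_3^+(\R)}\Phi(X)\,e^{-iT\tr X}
(\det X)^{3/2+is}\,\pi(X)\,d^\times X .
\]
We regard it as an operator on $L^2(\X)$ that vanishes on $\pi^\perp$.
For $\Psi\in C^\infty(\X)$ of mean zero, acting by multiplication, put
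\begin{equation}\label{eq:VT}
Q_T(\Phi,\Psi)=\sum_{\pi\in\cF}\iota_\pi\int_\R
\big|\Tr\big(\Psi\,Z_{\pi,T}(\Phi,s)\big)\big|^2\,ds .
\end{equation}

Let $G_2$ be the split group over $\Q$, and let $\SL_3\subset G_2$ be
generated by the long root subgroups. Let $T\mapsto u_T\in G_2(\R)$ be
the short root subgroup specified in \S\ref{sec:group}. For a
$\Q$-group $H$ we write $[H]=H(\Q)\backslash H(\A)$, with the
invariant probability measure.

\begin{theorem}\label{thm:identity}
There is a bilinear map $(\Phi,\Psi)\mapsto F_{\Phi,\Psi}$, with values
in the smooth rapidly decreasing cuspidal functions on $[G_2]$ of some
fixed level, such that for every $T\in\R$,
\begin{equation}\label{eq:identity}
Q_T(\Phi,\Psi)=\int_{[\SL_3]}|F_{\Phi,\Psi}(g\,u_T)|^2\,dg .
\end{equation}
\end{theorem}

The function $F_{\Phi,\Psi}$ does not depend on $T$. This is what
allows us to pass to the limit.

\begin{theorem}\label{thm:limit}
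There is $\delta\in(0,1)$ such that, for fixed $\Psi$ and $T\ge1$,
\[
Q_T(\Phi,\Psi)=\int_{[G_2]}|F_{\Phi,\Psi}|^2+O(T^{-\delta}),
\]
uniformly for $\Phi$ in bounded subsets of $C_c^\infty(\GL_3^+(\R))$.
\end{theorem}

\section{Sketch of proof}\label{sec:sketch}

This section is motivation only. For large $R$, consider
\begin{equation}\label{eq:sketch}
c(m)=\int_\X\Psi(x)\sum_{\gamma\in\cO,\ \nr\gamma=m}
\Phi\Big(\frac{x^{-1}\gamma x}R\Big)e^{-iT\tr\gamma/R}\,dx .
\end{equation}
By the pretrace formula, $c(m)$ is a sum over $\pi$ of the $m$th Hecke
eigenvalue times a trace like the one in \eqref{eq:VT}. By
Rankin--Selberg theory, the Hecke eigenvalues of distinct $\pi$ are
orthogonal on average over $m$. Hence the normalized mean square of
$c(m)$ tends to a variance sum as $R\to\infty$.

The terms of \eqref{eq:sketch} with a given characteristic polynomial
form a Fourier coefficient of the lift $F$. Summing them with
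$\nr\gamma$ fixed gives a Whittaker coefficient of $F|_{\SL_3}$, and
the factor $e^{-iT\tr\gamma/R}$ is produced by translating $F$ by
$u_T$. The mean square of these Whittaker coefficients recovers the
$L^2$-norm on $[\SL_3]$. Comparing the two evaluations gives
\eqref{eq:identity}. The actual proof uses all the Whittaker
coefficients, indexed by pairs $(m_1,m_2)$.

Finally, $e^{-iT\tr X}$ has frequency $TX$ at the point $X$. It
therefore selects those $(\pi,s)$ for which $(\nu_\pi+s)/T$ is the
spectrum of a matrix in the support of $\Phi$. We choose the dependence
of $\Phi$ on the eigenvalues to produce $h$, and its dependence on the
eigenvectors to produce $\mu_\pi$.

\section{Local preliminaries}\label{sec:local}

\subsection{Notation}
Let $A$, $N_0$, $M$ be the subgroups of $G$ consisting of the positive
diagonal, the upper unipotent, and the diagonal sign matrices. Let
$\mathfrak n=\operatorname{Lie}N_0$. We identify triples with diagonal
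matrices, and a scalar $s$ with $(s,s,s)$. Put
\[
\cD=\{\lambda\in\R^3:\lambda_1>\lambda_2>\lambda_3>0\}.
\]
Let $\cU$ be the open set of real matrices $X$ conjugate to an element
$\lambda(X)$ of $\cD$. The map $(k,n,\lambda)\mapsto k^{-1}(\lambda+n)k$
identifies $\cU$ with the quotient of $K\times\mathfrak n\times\cD$ by
$M$.

A \emph{symbol} is a family $\Phi_T$, $T\ge1$, that is supported in a
fixed compact subset of $\cU$ and has an asymptotic expansion
$\sum_{j\ge0}T^{-j}\Phi_j$ in $C^\infty$. We call $\Phi_0$ its
\emph{leading term}. An operator is \emph{negligible} if its trace norm
is $O(T^{-J})$ for each $J$, and $\equiv$ denotes equality up to a
negligible operator. Given $\pi,s,T$, we write
\[
\lambda=(\nu_\pi+s)/T .
\]

\subsection{Localization}

\begin{lemma}\label{lem:localize}
Let $\Phi$ be a symbol. Let $\cD_0\subset\cD$ be a compact neighborhood
of the set of spectra of the elements of its support. Let $\pi$ be
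irreducible and unitary, and suppose that no permutation of $\lambda$
lies in $\cD_0$. Then $Z_{\pi,T}(\Phi,s)$ has trace norm
$O((T+|\nu_\pi|+|s|)^{-J})$ for each $J$.
\end{lemma}

\begin{proof}
By unitarity, the multiset of entries of $\lambda$ is stable under
complex conjugation. So if the entries have distinct real parts, they
are real. It follows that $\lambda$, modulo permutations, stays a fixed
distance from those spectra. With $p_j$ the $j$th power sum, we get
\[
\sum_{j=1}^3|p_j(\lambda)-\tr X^j|^2\gg(1+|\lambda|)^2
\]
on the support of $\Phi$. Hence we may write
$\Phi=\sum_j(p_j(\lambda)-\tr X^j)\Phi^{(j)}$, where all derivatives of
$\Phi^{(j)}$ are $O((1+|\lambda|)^{-1})$.

By the Harish-Chandra isomorphism, a central element of degree $j$ in
the enveloping algebra acts on $\pi\otimes\det^{3/2+is}$ by
$p_j(\nu_\pi+s)$. Integrating it by parts gives
\[
Z_{\pi,T}\big((p_j(\lambda)-\tr X^j)\Phi^{(j)},s\big)
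=T^{-1}Z_{\pi,T}(L_j\Phi^{(j)},s),
\]
where $L_j$ is a differential operator depending polynomially on $1/T$.
Iteration proves the required bound for the operator norm.

To pass to the trace norm, first apply a fixed power of $1+\Omega_K$,
where $\Omega_K\ge0$ is the Casimir operator of $K$. This costs a fixed
power of $T$. A large negative power of $1+\Omega_K$ has bounded trace
on $\pi$, because each $K$-type occurs with multiplicity at most its
dimension.
\end{proof}

\subsection{Operators on the principal series}
For the rest of \S\ref{sec:local}, $\lambda$ ranges over a fixed
compact subset of $\cD$. Then $\nu=\nu_\pi\in\cC$. The unitary
principal series of $G$ are irreducible, so $\pi$ is one of them. It
consists of the functions with
\[
f(namg)=a^{i\nu+\rho}\,\tau(m)f(g),\qquad \rho=(1,0,-1),
\]
for one of the four characters $\tau$ of $M$, which we call the
\emph{type} of $\pi$. We restrict these functions to $K$ and describe
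operators by kernels on $K\times K$. For $(k,k')\in K\times K$ put
$\kappa=k'k^{-1}$.

The three entries of $\kappa$ below the diagonal are coordinates
$u(\kappa)$ near $\kappa=1$, and they vanish simultaneously only on
$M$. For $n\in\mathfrak n$, the number $\tr(n\kappa)$ is the natural
pairing of $n$ with $u(\kappa)$. Fix a class function $\chi$ on $K$
that is smooth, has small support, and equals $1$ near $1$. For a
symbol $\Phi$, let $\Op_\lambda(\Phi)$ be the operator on $\pi$ with
kernel
\[
T^3\chi(\kappa)\int_{\mathfrak n}\Phi\big(k^{-1}(\lambda+n)k\big)\,
e^{-iT\tr(n\kappa)}\,dn .
\]

We use the usual reduction of amplitudes to symbols. Suppose that a
kernel invariant under $(k,k')\mapsto(mk,mk')$, $m\in M$, has the form
\begin{equation}\label{eq:amplitude}
T^3\int_{\mathfrak n}a(k,\kappa,n,\lambda)\,e^{-iT\tr(n\kappa)}\,dn ,
\end{equation}
with $a$ smooth, compactly supported, and supported near $\kappa=1$.
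By averaging we may take $a$ to be $M$-invariant. Expand $a$ in a
Taylor series in $u(\kappa)$ and integrate by parts in $n$. Each factor
of $u(\kappa)$ gains $T^{-1}$. So the operator is
$\equiv\Op_\lambda(\Phi)$ for a symbol $\Phi$ whose terms are
derivatives of $a$ at $\kappa=1$, and whose leading term is
$a(k,1,n,\lambda)$.

\begin{lemma}\label{lem:zeta}
For each symbol $\Phi$ there is a symbol $\Phi^+$ with the same leading
term such that
\[
Z_{\pi,T}(\Phi,s)\equiv c_1T^{-9/2}\gamma_T(\lambda)\Op_\lambda(\Phi^+),
\qquad \gamma_T(\lambda)=\prod_j(\lambda_j/e)^{iT\lambda_j},
\]
where $c_1\neq0$ is absolute. Conversely, any symbol may be taken as
$\Phi^+$ for a suitable $\Phi$. Neither passage enlarges supports.
\end{lemma}

\begin{proof}
Write $kX=bk'$, where $b=d+n$ with $d$ positive diagonal and
$n\in\mathfrak n$. A left Haar measure on the group of such $b$ is
$d_1^{-3}d_2^{-2}d_3^{-1}\,db$. Up to a constant, the kernel of
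$Z_{\pi,T}(\Phi,s)$ is therefore
\[
\int\Phi(k^{-1}b\kappa k)\,e^{-iT\tr(n\kappa)}
\prod_je^{-iTd_j\kappa_{jj}}\,d_j^{-1/2+iT\lambda_j}\,db .
\]
Here $b$ lies in a compact set of invertible matrices. Integration by
parts in $n$ lets us assume that $\kappa$ is close to some $m\in M$.
The eigenvalues of $b\kappa$ are then close to the numbers $d_jm_j$.
They must be positive, so $m=1$.

Replace $d_j$ by $d_j/\kappa_{jj}$. This introduces the factor
$\exp(-iT\sum_j\lambda_j\log\kappa_{jj})$. The sum vanishes to second
order at $\kappa=1$, so it equals $\tr(n_0\kappa)$ for a smooth
$\mathfrak n$-valued function $n_0(\kappa,\lambda)$ with
$n_0(1,\lambda)=0$. We absorb it by translating $n$.

The remaining phase in $d$ is $\sum_j(\lambda_j\log d_j-d_j)$. Its only
critical point is $d=\lambda$. The Hessian there cancels the factor
$\prod_j d_j^{-1/2}$. Stationary phase thus gives
$c_1T^{-9/2}\gamma_T(\lambda)$ times an asymptotic series of kernels
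\eqref{eq:amplitude}. The first amplitude equals
$\Phi_0(k^{-1}(\lambda+n)k)$ at $\kappa=1$.

We obtain $\Phi^+\sim(1+T^{-1}L_1'+T^{-2}L_2'+\cdots)\Phi$ with
differential operators $L_j'$ on $\cU$. This series is formally
invertible, so the converse follows by Borel summation.
\end{proof}

\subsection{Minimal $K$-types}
Fix a bi-$K$-invariant function $\phi\in C_c^\infty(G)$. Let $P_\pi$ be
the projection onto the minimal $K$-type, divided by its rank. Put
\[
P_\pi^\phi=\int_G\phi(g)\,\pi(g)P_\pi\pi(g)^{-1}\,dg .
\]
For $\beta\in C_c^\infty(\cD)$ define $\Phi_\beta\in C_c^\infty(\cU)$ by
\begin{equation}\label{eq:Phibeta}
\Phi_\beta(g\lambda g^{-1})=\beta(\lambda)\int_A\phi(ga)\,da
\qquad(g\in G,\ \lambda\in\cD).
\end{equation}

\begin{lemma}\label{lem:projector}
For each type $\tau$ there is a symbol $\Phi^\tau$ such that, for $\pi$
of type $\tau$,
\[
Z_{\pi,T}(\Phi_\beta+T^{-1}\Phi^\tau,s)\equiv
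c_2T^{-3/2}\gamma_T(\lambda)\beta(\lambda)\Delta(\lambda)\,P_\pi^\phi .
\]
The constant $c_2\ne0$ is absolute. In particular, it does not depend
on $\tau$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:zeta}, it is enough to show that
$T^3\beta(\lambda)\Delta(\lambda)P^\phi_\pi\equiv\Op_\lambda(\Phi)$ for
a symbol whose leading term is an absolute nonzero multiple of
$\Phi_\beta$.

Write $P_\pi=\sum_jf_j\otimes\overline{f_j}$. The restrictions of the
$f_j$ to $K$ depend only on $\tau$, and $\sum_j|f_j|^2=1$ on $K$. The
kernel of $P_\pi^\phi$ is
\[
\int_G\phi(g)\sum_jf_j(kg)\overline{f_j(k'g)}\,dg .
\]
Write $g\in N_0e^{H(g)}\mathsf k(g)$ for the Iwasawa decomposition.
The integral has phase $T\langle\lambda,H(kg)-H(k'g)\rangle$, and its
amplitude is independent of $T$.

The derivative of $\langle\lambda,H(kge^{tW})\rangle$ at $t=0$, for
symmetric traceless $W$, is $\tr(\mathsf k(kg)^{-1}\lambda\,\mathsf k(kg)W)$.
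Since $\lambda$ is regular, a critical point of the phase requires
$\mathsf k(k'g)\in M\mathsf k(kg)$, that is, $\kappa\in M$. So we may
cut the kernel off near $M$. The four resulting pieces define the same
operator on $\pi$, and we consider the one near $\kappa=1$.

The integrand is right $K$-invariant, so we may put $g=k^{-1}b$ with
$b=n_1a\in N_0A$. The measure is $a^{-2\rho}\,dn_1\,da$. The phase is
$T\langle\lambda,H(b)-H(\kappa b)\rangle$, and it vanishes at
$\kappa=1$. For antisymmetric $W$ we have
\[
\frac d{dt}\Big|_{t=0}\langle\lambda,H(e^{tW}b)\rangle
=\tr(\lambda\,b^{-1}Wb)=\tr\big((n_1\lambda n_1^{-1}-\lambda)W\big).
\]
Hence the phase equals $-T\tr(n\kappa)$, where
$n=n(\kappa,b,\lambda)\in\mathfrak n$ is smooth and
$n(1,b,\lambda)=n_1\lambda n_1^{-1}-\lambda$.

At $\kappa=1$, the map $n_1\mapsto n$ is a diffeomorphism
$N_0\to\mathfrak n$ with Jacobian $\Delta(\lambda)$. For $\kappa$ near
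$1$ we may therefore use $n$ in place of $n_1$ on the support of the
integrand. This gives $T^{-3}$ times a kernel \eqref{eq:amplitude}. Its
amplitude at $\kappa=1$ is a constant multiple of
$\Delta(\lambda)^{-1}\int_A\phi(k^{-1}n_1a)\,da$. Since
$k^{-1}(\lambda+n)k=(k^{-1}n_1)\lambda(k^{-1}n_1)^{-1}$, this is what we
needed.
\end{proof}

\section{Global preliminaries}\label{sec:global}

\subsection{Hecke operators}\label{sec:hecke}
Write $\tr$ and $\nr$ for the reduced trace and norm on $D$, and $X^\#$
for the adjugate, so that $XX^\#=\nr X$. Strong approximation
identifies $\X$ with $[\PD]/\widehat\cO^\times$. By \cite{Ba},
multiplicity one and strong multiplicity one hold for $\PD$. The
members of $\cF$ correspond to distinct cuspidal representations of
$\GL_3(\A)$ with trivial central character and bounded conductor.

Let $m_1,m_2\ge1$ be prime to $S$, and let $\gamma\in\cO$ have norm
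$m_1^2m_2$. Let $\sigma(m_1,\gamma)$ be the sum of the positive
integers $d$ for which
\[
(m_1,\ \gamma,\ \gamma^\#/m_1,\ m_2)\in d\,(\Z\oplus\cO\oplus\cO\oplus\Z).
\]
The Hecke operator with weights $\sigma(m_1,\gamma)$ acts on $\pi$ by
$m_1m_2\,a_\pi(m_1,m_2)$, where $a_\pi$ denotes the usual normalized
Fourier coefficients on $\GL_3$.

To see this, take $m_1=p^a$ and $m_2=p^b$, and let $\gamma$ have
elementary divisors $p^{e_1},p^{e_2},p^{e_3}$ with $e_1\ge e_2\ge e_3$.
Then $\sigma(m_1,\gamma)=1+p+\dots+p^j$, where
\[
j=\min(a,\ b,\ e_3,\ a+b-e_1).
\]
This is the Kazhdan--Lusztig polynomial for the weight $(e_1,e_2,e_3)$
in the representation of $\GL_3$ of highest weight $(a+b,a,0)$. The
claim is thus the Kato--Lusztig formula \cite{Gr}.

By Cauchy's identity,
\begin{equation}\label{eq:RS}
\sum_{m_1,m_2}\frac{a_\pi(m_1,m_2)\overline{a_{\pi'}(m_1,m_2)}}
{(m_1^2m_2)^z}=\frac{L^S(z,\pi\times\widetilde{\pi'})}{\zeta^S(3z)} .
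\end{equation}
In $\operatorname{Re}z\ge3/4$ this is holomorphic, except for a simple
pole at $z=1$ when $\pi=\pi'$. The residue is $\iota_\pi$ times a
positive constant depending only on $S$. Away from the pole, the
convexity bound is polynomial in $|z|$, $|\nu_\pi|$ and $|\nu_{\pi'}|$.
By Weyl's law, $\sum_{|\nu_\pi|\le T}\iota_\pi$ grows polynomially.

\subsection{A form of $E_6$}\label{sec:group}
Let $E$ be the adjoint $\Q$-group of type $E_6$ and rank two attached
to $D$; see \cite{GS2}. It contains the commuting subgroups $G_2$ and
$\PD$. The diagonal torus of $\SL_3\subset G_2$ is a maximal split
torus of $E$. Let $\eps_1,\eps_2,\eps_3$ be its coordinate characters.

The long roots $\eps_i-\eps_j$ have the one-dimensional root groups
$x_{ij}(t)\in\SL_3$. The short roots $\pm\eps_i$ have root groups
isomorphic to $D$. The group $\PD$ acts on these by conjugation, and
their scalar elements lie in $G_2$. We write
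\[
v(X),\qquad v'(X),\qquad n(X)
\]
for the root elements attached to $-\eps_3$, $\eps_1$, $\eps_2$
respectively.

We need three unipotent subgroups:
\[
N=\langle x_{23},v,v',x_{12},x_{13}\rangle,\qquad
N'=\langle x_{13},v,n,x_{21},x_{23}\rangle,\qquad
U=\langle x_{13},x_{23}\rangle .
\]
The groups $N$ and $N'$ are Heisenberg groups, with centers $x_{13}$
and $x_{23}$. They are the unipotent radicals of parabolic subgroups
with Levi factors $L$ and $L'$. The derived groups of $L$ and $L'$ are
images of $\SL_2(D)$, with roots $\pm\eps_2$ and $\pm\eps_1$. Let
$\varpi$ be the character by which $L$ acts on $x_{13}$.

We write $\SL_2$ for the upper left block of $\SL_3$. It commutes with
$v$. Put
\[
d(y)=\diag(y^{-1},y,1),\qquad t_R=\diag(R^{-2},R,R),\qquad
u_T=v(-T/2\pi).
\]

Let $\psi$ be the standard character of $\A/\Q$, with
$\psi_\infty(t)=e^{2\pi it}$. To $\xi=(a,B,C,e)$ in
$\Q\oplus D\oplus D\oplus\Q$ we attach the character
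\[
\psi_\xi\big(x_{23}(t)v(Y)v'(Y')x_{12}(t')\big)
=\psi\big(at+\tr BY+\tr CY'+et'\big)
\]
of $N(\A)$. The parametrizations can be normalized so that
\begin{equation}\label{eq:conj}
\psi_{(1,0,0,0)}\big(n(X)\,\cdot\,n(X)^{-1}\big)=\psi_{(1,X,X^\#,\nr X)} .
\end{equation}
We say that $\xi$ has \emph{rank one} if it lies in the geometric
$L$-orbit of $(1,0,0,0)$. Such elements satisfy $B^\#=aC$ and
$C^\#=eB$. Those with $a=1$ are the elements in \eqref{eq:conj}. Since
$D$ is a division algebra, the rational ones with $a=0$ have $B=C=0$.

\subsection{The minimal representation}\label{sec:minimal}
The group $E(\A)$ has an automorphic minimal representation
$\Pi\cong\bigotimes\Pi_v$ \cite{GS1,GS2}. We work with its smooth
vectors $\theta$, which are functions of uniform moderate growth on
$[E]$. For $p\notin S$, the group $E$ is split over $\Q_p$, and $\Pi_p$
is its unramified minimal representation. We use three known
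properties of $\Pi_p$ at these primes.

\begin{enumerate}
\item[(M1)] \cite[\S6]{MS} For $\xi\ne0$, the space of
$(N(\Q_p),\psi_\xi)$-coinvariants of $\Pi_p$ vanishes unless $\xi$ has
rank one. In that case it is a line, on which the stabilizer of $\xi$
in $L(\Q_p)$ acts by $|\varpi|^2$.

\item[(M2)] \cite[\S1.1]{KP} Let $\ell$ be a nonzero
$(N(\Q_p),\psi_{(1,0,0,0)})$-functional, and let $\theta_p$ be the
spherical vector for the integral structure given by $\cO$. Then
$\ell(\theta_p)\ne0$, and
\[
\ell\big(n(X)d(y)\theta_p\big)=|y|^{-2}(1+p+\dots+p^j)\,\ell(\theta_p).
\]
Here $j$ is the valuation of the vector $(y,X,X^\#/y,\nr X/y^2)$, and
the sum is zero if $j<0$.

\item[(M3)] \cite{KS,GS1} The $(x_{23}(\Q_p),\psi)$-coinvariants of
$\Pi_p$ form an irreducible representation of $N'(\Q_p)$. On it,
$\SL_2(D_p)$ acts by the Weil representation.
\end{enumerate}

Write $\theta_\xi$ for the Fourier coefficient of $\theta$ along $[N]$
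with respect to $\psi_\xi$, and put $W_\theta=\theta_{(1,0,0,0)}$. By
(M1), $\theta_\xi=0$ unless $\xi$ is zero or has rank one.

Suppose that $\xi$ has rank one and is fixed by a $\Q$-subgroup $H$ of
$L$ with weak approximation. The relation
$\theta_\xi(lg)=|\varpi(l)|^2\theta_\xi(g)$ holds for $l\in H(\Q)$. By
(M1) it also holds for $l\in H(\Q_p)$ with $p\notin S$. By density it
holds for all $l\in H(\A)$. In particular,
\begin{equation}\label{eq:equivariance}
W_\theta(xg)=W_\theta(g)\quad(x\in\PD(\A)),\qquad
W_\theta(t_Rg)=R^{-6}W_\theta(g)\quad(R\in\R_{>0}).
\end{equation}
From \eqref{eq:conj} we also obtain
\begin{equation}\label{eq:Ucoefficient}
\int_{[U]}\theta(ug)\,\overline{\psi(u_{23})}\,du
=\sum_{\gamma\in D}W_\theta(n(\gamma)g).
\end{equation}

\subsection{The lift to $G_2$}
For $\theta\in\Pi$ and $\Psi\in C^\infty(\X)$ of mean zero, define
\[
F_\theta(g)=\int_{[\PD]}\Psi(x)\,\theta(gx)\,dx\qquad(g\in G_2(\A)).
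\]
The domain of integration is compact.

\begin{lemma}\label{lem:cuspidal}
The constant term of $F_\theta$ along $U$ vanishes. Consequently
$F_\theta$ is cuspidal, and it decreases rapidly together with its
derivatives, uniformly for $\theta$ in bounded sets of fixed level.
\end{lemma}

\begin{proof}
We have $\theta_U=\theta_N+\sum_{e\ne0}\theta_{(0,0,0,e)}$. We claim
that each term is left invariant under $\PD(\R)=G$. For $e\neq0$ this
was shown in \S\ref{sec:minimal}.

The same expansion shows that $\theta_U$ is left invariant under
$v(D_\A)$ and $v'(D_\A)$. Conjugating by the Weyl element of
$\SL_2(\Q)$, we see that it is also left invariant under $n(D_\A)$. The
group generated by $U,v,v',n$ is normalized by $x_{12}$, and $\theta_N$
is the average of $\theta_U$ over $[x_{12}]$. So $\theta_N$ is left
invariant under $n(D_\A)$. It is left invariant under $L(\Q)$, and
hence under the opposite root group as well. These two root groups
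generate the image of $\SL_2(D_\R)$, which contains $\PD(\R)$. This
proves the claim.

For $g\in G_2(\A)$, the function $x\mapsto\theta_U(gx)$ on $[\PD]$ is
therefore $G$-invariant, and its integral against $\Psi$ vanishes.
Each proper standard parabolic subgroup of $G_2$ contains $U$ as a
normal subgroup of its unipotent radical, so $F_\theta$ is cuspidal.
Cuspidal functions of uniform moderate growth decrease rapidly, with
the stated uniformity \cite[\S I.2]{MW}.
\end{proof}

\subsection{Test vectors}
Let $\Sigma=S\cup\{\infty\}$. We will fix an open interval
$I\subset\R_{>0}$ containing $1$, and the indicator function $\eta_S$
of a compact open neighborhood of $(1,0)$ in $\Q_S^\times\times\Q_S$.
Let $f\in C_c^\infty(I\times\R\times\GL_3^+(\R))$. We say that
$\theta\in\Pi$ has \emph{profile} $f$ if it is spherical outside
$\Sigma$ and
\[
W_\theta\big(n(X)d(y)x_{21}(t)\big)
=f(y_\infty,t_\infty,X_\infty)\,\eta_S(y_S,t_S)\,1_{\cO_S^\times}(X_S)
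\]
for all $(y,t,X)\in\Q_\Sigma^\times\times\Q_\Sigma\times D_\Sigma$. By
\eqref{eq:conj}, and because $u_T$ commutes with $\SL_2$,
\begin{equation}\label{eq:translate}
u_T\theta\ \text{ then has profile }\ f\,e^{-iT\tr X}.
\end{equation}

\begin{lemma}\label{lem:test}
For suitable $I$ and $\eta_S$, each $f$ is the profile of a vector of
fixed level that depends linearly and continuously on $f$.
\end{lemma}

\begin{proof}
The coefficient $W$ is not identically zero on $\Pi$. Otherwise
\eqref{eq:Ucoefficient} would show that every $\theta$ is left
invariant under $U(\A)$ and its rational conjugates, which is
impossible because $\Pi_p$ is infinite-dimensional. By (M1) and (M2),
there is $\theta_0$, spherical outside $\Sigma$, with
$W_{\theta_0}(1)\ne0$.

For $y\in\Q_\Sigma^\times$ consider the function
\[
\varphi_{\theta,y}(t,X)=W_\theta\big(d(y)n(X)x_{21}(t)\big)
=W_\theta\big(n(yX)d(y)x_{21}(t)\big)
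\]
on $\Q_\Sigma\times D_\Sigma$. It is smooth and of moderate growth.
The function $W_\theta$ transforms on the left by $\psi(x_{23})$ under
the maximal abelian subgroup $\langle x_{13},v,x_{23}\rangle$ of $N'$.
Hence $N'(\Q_\Sigma)$ acts on $\varphi_{\theta,y}$ by the Schr\"odinger
representation $\varrho_y$ with central character $\psi(y\,\cdot)$.

Choose a test function $\zeta$ such that
$\langle\varphi_{\theta_0,y},\zeta\rangle\ne0$ for $y$ in a
neighborhood of $1$. Choose $I$ and $\eta_S$ so that profiles are
supported over this neighborhood. Let $\varphi_y$ be the function
prescribed by $f$. The rank one operators
\[
\varphi\longmapsto
\frac{\langle\varphi,\zeta\rangle}{\langle\varphi_{\theta_0,y},\zeta\rangle}\,
\varphi_y
\]
have Schwartz--Bruhat kernels that are smooth and compactly supported
in $y$. By Fourier inversion they equal $\varrho_y(k)$ for a
Schwartz--Bruhat function $k$ on $N'(\Q_\Sigma)$, which depends
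linearly and continuously on $f$. Its support at $S$ lies in a fixed
compact set. The vector $\int k(n')\,n'\theta_0\,dn'$ has the required
properties.
\end{proof}

The next lemma is needed only to identify the density in
\eqref{eq:main}.

\begin{lemma}\label{lem:weil}
Let $\mathcal Y\in\operatorname{Lie}G_2(\R)$ be a root vector for
$-\eps_1$. There are real constants $\alpha\ne0$, $\alpha'$, $\alpha''$
with the following property. If $\theta$ has profile $f$, then
$\mathcal Y\theta$ has profile
\[
iy\,\square f+\alpha''y^{-1}\tr(X)\,\partial_tf,\qquad
\square=\alpha\tr(\partial_X^2)+\alpha'(\tr\partial_X)^2 .
\]
\end{lemma}

\begin{proof}
Put $P\theta(t,X)=W_\theta(n(X)x_{21}(t))$ for $(t,X)\in\A\times D_\A$.
The map $P$ is $N'(\A)$-equivariant. It takes values in the
Schwartz--Bruhat space, by the Dixmier--Malliavin theorem for $N'$.
Moreover $\sum_{\Q\times D}P\theta$ is the $(x_{23},\psi)$-coefficient
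of $\theta$ at the identity.

Let $\omega$ be the Weil representation. Consider the elements
$m\in\SL_2(D_\A)$ for which $P\circ m=\omega(m)\circ P$, for one of the
two metaplectic lifts of $m$. They form a closed subgroup. It contains
$\SL_2(D_p)$ for $p\notin S$, by (M3) and Schur's lemma. It also
contains $\SL_2(D)$. Indeed, for rational $m$, the two
$N'(\A)$-equivariant maps $P$ and $\omega(m)^{-1}Pm$ have the same sum
over rational points, by automorphy and Poisson summation, and are
therefore equal. By strong approximation, the subgroup is all of
$\SL_2(D_\A)$.

So $\mathcal Y$ acts on $P\theta$ by a quadratic operator, determined
by the action of $\operatorname{ad}\mathcal Y$ on
$\operatorname{Lie}N'$. That action is $\PD$-equivariant and follows
the root string
\[
\eps_1-\eps_3\ \longrightarrow\ -\eps_3\ \longrightarrow\ \eps_2\
\longrightarrow\ \eps_2-\eps_1 .
\]
These four root spaces act by constant multiples of $t$, $X$,
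$\partial_X$ and $\partial_t$. The middle arrow is bijective, by
$\mathfrak{sl}_2$-theory. It contributes $i$ times a nondegenerate real
invariant quadratic form in $\partial_X$, which is $i\square$. The
outer arrows contribute a real multiple of $\tr(X)\partial_t$. This is
the assertion for $y=1$. Conjugation by $d(y)$ gives the general case.
\end{proof}

\subsection{Equidistribution of translates}

\begin{lemma}\label{lem:equid}
There are $\delta\in(0,1)$ and $j$ such that, for smooth $F$ on $[G_2]$
of a fixed level and $T\ge1$,
\[
\int_{[\SL_3]}F(gu_T)\,dg=\int_{[G_2]}F+O\big(T^{-\delta}\|F\|_{C^j}\big).
\]
\end{lemma}

\begin{proof}
We use the thickening argument of Eskin and McMullen \cite{EM}. By
strong approximation we may work in $\Gamma'\backslash G_2(\R)$ for a
congruence lattice $\Gamma'$, with a finite volume orbit of
$H=\SL_3(\R)$.

In the short root copy of $\SL_2(\R)$ that contains $u_T$, write
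\[
u_T=h_0\,a\,k,\qquad
a=\exp\begin{pmatrix}0&r\\r&0\end{pmatrix},\qquad e^{2|r|}\asymp T,
\]
with $h_0$ diagonal and $k\in\SO(2)$. Then $h_0\in H$, and $k$ can be
absorbed into $F$. Let $\mathfrak p$ be the sum of the eigenspaces of
$\Ad(a^{-1})$ with eigenvalue at most $1$.

We claim that $\mathfrak h+\mathfrak p=\mathfrak g_2$. Under the
commuting long and short copies of $\SL_2$,
\[
\mathfrak g_2=\mathfrak{sl}_2^{\rm long}\oplus\mathfrak{sl}_2^{\rm short}
\oplus\big(\R^2\otimes\{\text{cubic forms in }x,y\}\big).
\]
Both subalgebras contain the first summand. In the second,
$\mathfrak h$ contains the diagonal, and $\mathfrak p$ contains the
Borel subalgebra fixing the line through $x\pm y$. These are
complementary. In the third, $\mathfrak h$ corresponds to the span of
$x^3$ and $y^3$, and $\mathfrak p$ to the multiples of $(x\pm y)^2$.
These are also complementary, which proves the claim.

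Choose a complement $\mathfrak q\subset\mathfrak p$ to $\mathfrak h$.
For $Z\in\mathfrak q$ with $|Z|\le\eps$, we have
$F(ge^Za)=F(ga)+O(\eps\|F\|_{C^1})$. Cut the orbit of $H$ off smoothly
at height $\eps^{-1}$, losing mass $O(\eps^c)$ for some $c\in(0,1]$.
Then average over $Z$ against a bump function of radius $\eps$. The
resulting measure has a smooth density with Sobolev norms
$\eps^{-O(1)}$. By exponential mixing on $\Gamma'\backslash G_2(\R)$,
the total error is $O((\eps^c+\eps^{-O(1)}T^{-c'})\|F\|_{C^j})$ with
$c'>0$. Take $\eps$ to be a small negative power of $T$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

Below, $c$ denotes positive constants that depend only on $D$ and on
the choices fixed in \S\ref{sec:global}. Its value may change from line
to line.

\begin{proof}[Proof of Theorem \ref{thm:identity}]
We show that, for every $\theta$ with a profile $f$,
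\begin{equation}\label{eq:general}
\int_{[\SL_3]}|F_\theta(gu_T)|^2\,dg
=c\int_I\int_\R Q_T\big(f(y,t,\cdot),\Psi\big)\,y\,dt\,dy .
\end{equation}
The theorem then follows. Fix a real function
$\eta\in C_c^\infty(I\times\R)$ with $\eta(1,0)\ne0$ and
$c\iint\eta^2y\,dt\,dy=1$. Put $F_{\Phi,\Psi}=F_\theta$, where $\theta$
is the vector of profile $\eta\otimes\Phi$ given by Lemma
\ref{lem:test}.

By \eqref{eq:translate}, it suffices to prove \eqref{eq:general} for
$T=0$.

\emph{Step 1: unfolding.} Put
\[
z_R=\diag(R^{-1/2},R^{-1/2},R)=t_R\,d(R^{-3/2})\in\SL_3(\R),
\]
\[
\mathcal I(R)=\int_{[\SL_2]}\int_{[U]}|F_\theta(ugz_R)|^2\,du\,dg .
\]
Translation by $z_R$ expands the horospherical orbits of $U$. These
equidistribute, and $F_\theta$ is bounded, so
$\mathcal I(R)\to\int_{[\SL_3]}|F_\theta|^2$ as $R\to\infty$.

Apply Parseval's formula on $[U]$. The constant term vanishes by Lemma
\ref{lem:cuspidal}. The other characters form one orbit of
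$\SL_2(\Q)$, with stabilizer $x_{12}(\Q)$. Unfold the integral over
$[\SL_2]$, insert \eqref{eq:Ucoefficient}, and apply Parseval's formula
on $[x_{12}]$. By \eqref{eq:conj}, the last step sorts the elements
$\gamma$ by their norm. Using \eqref{eq:equivariance}, we find
\[
\mathcal I(R)=R^{-9}\int_{x_{12}(\A)\backslash\SL_2(\A)}\sum_{m\in\Q}
\Big|\int_{[\PD]}\Psi(x)\sum_{\substack{\gamma\in D\\ \nr\gamma=m}}
W_\theta\Big(n\Big(\frac{x^{-1}\gamma x}R\Big)g\Big)dx\Big|^2dg .
\]
Division by $R$ takes place only at the real place. The factor $R^{-9}$
is the product of $R^{-12}$, which comes from $t_R$, and $R^3$, which
comes from the substitution $g\mapsto d(R^{3/2})g$. The measure $dg$ is
additive Haar measure on the bottom row of $g$.

\emph{Step 2: the local integrals.} The bottom row of $d(y)x_{21}(t)$
is $(yt,y)$, so the measure at $\Sigma$ is $|y|\,dt\,dy$. The places in
$S$ contribute a constant and the condition $\gamma\in\cO_S^\times$.

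Outside $\Sigma$, by (M2), only the cosets
$d(m_1)\prod_{p\notin S}\SL_2(\Z_p)$ contribute, where $m_1$ is a
positive integer prime to $S$. Such a coset has measure $c\,m_1^{-2}$.
On it, the local factors multiply to $m_1^2\sigma(m_1,\gamma)$, and they
force $m=m_1^2m_2$. We may take $x\in\X$.

Fix $(y,t)$ and write $\Phi=f(y,t,\cdot)$. Up to a constant, the
corresponding contribution to $\mathcal I(R)$ is
\begin{equation}\label{eq:classical}
R^{-9}\sum_{m_1,m_2}m_1^2\,\Big|\int_\X\Psi(x)
\sum_{\substack{\gamma\in\cO\\ \nr\gamma=m_1^2m_2}}
\sigma(m_1,\gamma)\,\Phi\Big(\frac{x^{-1}\gamma x}R\Big)dx\Big|^2 .
\end{equation}

\emph{Step 3: orthogonality.} For $r>0$ put
\[
b_\pi(r)=\Tr\Big(\Psi\int_G\Phi(rg)\,\pi(g)\,dg\Big).
\]
These functions are supported in a fixed compact subset of
$\R_{>0}$. They and their derivatives decay rapidly in $|\nu_\pi|$,
uniformly in $(y,t)$.

Let $r=(m_1^2m_2)^{1/3}/R$. By the pretrace formula and
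\S\ref{sec:hecke}, the integral in \eqref{eq:classical} is
$m_1m_2\sum_{\pi\in\cF}a_\pi(m_1,m_2)b_\pi(r)$. The constant functions
contribute nothing, because $\Psi$ has mean zero. So
\eqref{eq:classical} equals
\[
R^{-3}\sum_{m_1,m_2}r^6\,
\Big|\sum_{\pi\in\cF}a_\pi(m_1,m_2)\,b_\pi(r)\Big|^2 .
\]
Expand the square, apply Mellin inversion, and move the contour in
\eqref{eq:RS} to $\operatorname{Re}z=3/4$. The sums over $\pi$ and
$\pi'$ converge absolutely, and we obtain
\[
c\sum_{\pi\in\cF}\iota_\pi\int_0^\infty|b_\pi(r)|^2\,r^8\,dr+O(R^{-3/4}).
\]
Finally, $\int_0^\infty b_\pi(r)\,r^{9/2+3is}\,dr/r$ is a constant
multiple of $\Tr(\Psi Z_{\pi,0}(\Phi,s))$. By Plancherel's formula, the
main term is $c\,Q_0(\Phi,\Psi)$. Letting $R\to\infty$ proves
\eqref{eq:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Apply Lemma \ref{lem:equid} to $|F_{\Phi,\Psi}|^2$ in
\eqref{eq:identity}. Lemmas \ref{lem:cuspidal} and \ref{lem:test} bound
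its $C^j$-norm uniformly for $\Phi$ in a bounded set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a finite-dimensional space spanned by nonconstant Hecke--Maass
forms, and let $\Psi$ lie in it. Spherical convolution operators act on
this space, and some of them are invertible. Taking a polynomial in
one of these, we find a bi-$K$-invariant $\phi\in C_c^\infty(G)$ with
\begin{equation}\label{eq:reproduce}
\int_G\phi(g)\Psi(xg^{-1})\,dg=\Psi(x)
\end{equation}
for all such $\Psi$. Then $\Tr(\Psi P_\pi^\phi)=\mu_\pi(\Psi)$.

\emph{Step 1: existence of the limit.} Let $\mathcal H$ be the
$L^2$-space of $\cF\times\R$ with the measure $\iota_\pi\,ds$. Let
$\mathsf t_T(\Phi)\in\mathcal H$ be the function
$\Tr(\Psi Z_{\pi,T}(\Phi,s))$, so that
$\|\mathsf t_T(\Phi)\|^2=Q_T(\Phi,\Psi)$. For $\beta\in C_c^\infty(\cD)$
put
\[
\mathsf e_T(\beta)(\pi,s)=c_2T^{-3/2}\gamma_T(\lambda)\beta(\lambda)
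\Delta(\lambda)\,\mu_\pi(\Psi)
\]
when $\lambda\in\cD$, and $\mathsf e_T(\beta)(\pi,s)=0$ otherwise.

Apply Lemma \ref{lem:projector} for $\lambda$ in a large compact subset
of $\cD$, and Lemma \ref{lem:localize} elsewhere. We get
\[
\|\mathsf t_T(\Phi_\beta)-\mathsf e_T(\beta)\|
\le T^{-1}\sum_\tau\|\mathsf t_T(\Phi^\tau)\|+O(T^{-1}).
\]
Here we have enlarged the sum over representations of type $\tau$ to
all of $\cF$, by positivity. The right side is $O(T^{-1})$, by the
uniformity in Theorem \ref{thm:limit}.

Write $Q(\Phi_1,\Phi_2)=\langle F_{\Phi_1,\Psi},F_{\Phi_2,\Psi}\rangle$.
Theorem \ref{thm:limit} and polarization now give
\begin{equation}\label{eq:limit}
T^{-2}\sum_\pi\iota_\pi\,h(\nu_\pi/T)\,|\mu_\pi(\Psi)|^2
=Q(\Phi_{\beta_1},\Phi_{\beta_2})+O(T^{-\delta}),
\end{equation}
where
\[
h(\nu)=|c_2|^2\Delta(\nu)^2\int_\R(\beta_1\overline{\beta_2})(\nu+s)\,ds .
\]
Every $h\in C_c^\infty(\cC)$ has this form. The limit in
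\eqref{eq:limit} is a positive functional of $h$, hence a Radon measure
$m_\Psi$ on $\cC$. In the coordinates $\lambda=\nu+s$ on $\cD$,
\begin{equation}\label{eq:measure}
Q(\Phi_{\beta_1},\Phi_{\beta_2})
=|c_2|^2\int_\cD\beta_1\overline{\beta_2}\,\Delta^2\,dm_\Psi(\nu)\,ds .
\end{equation}

\emph{Step 2: two symmetries of $Q$.} We claim that multiplication by
$\det X$ and the operator $\square$ of Lemma \ref{lem:weil} are both
symmetric for $Q$ on $C_c^\infty(\cU)$.

For the first, note that
$\Op_\lambda(\det\cdot\,\Phi)=\lambda_1\lambda_2\lambda_3\Op_\lambda(\Phi)$.
By Lemmas \ref{lem:localize} and \ref{lem:zeta} and Theorem
\ref{thm:limit}, it follows that
\[
\|\mathsf t_T(\det\cdot\,\Phi)-\lambda_1\lambda_2\lambda_3\,\mathsf t_T(\Phi)\|
\ll T^{-1}.
\]
The multiplier is real wherever $\mathsf t_T(\Phi)$ is not negligible.
Letting $T\to\infty$ gives the symmetry.

For the second, combine \eqref{eq:general} with Lemma \ref{lem:equid}.
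If $\theta_1,\theta_2$ have profiles $f_1,f_2$, then
\[
\langle F_{\theta_1},F_{\theta_2}\rangle
=c\iint Q\big(f_1(y,t,\cdot),f_2(y,t,\cdot)\big)\,y\,dt\,dy .
\]
Take $f_j=\eta\otimes\Phi_j$. The Petersson product on $[G_2]$ is
invariant, so
\[
\langle F_{\mathcal Y\theta_1},F_{\theta_2}\rangle
+\langle F_{\theta_1},F_{\mathcal Y\theta_2}\rangle=0 .
\]
Insert Lemma \ref{lem:weil}. The terms containing $\partial_t$ vanish,
because $\int\eta\,\partial_t\eta\,dt=0$. What remains is
$Q(\square\Phi_1,\Phi_2)=Q(\Phi_1,\square\Phi_2)$.

\emph{Step 3: the density is constant.} The commutator
$\mathcal L=[\square,\det]$ is a real operator of first order. It is
skew for $Q$ by Step 2, and it is also skew for Lebesgue measure. Its
vector field at $X$ is $2\alpha X^\#+2\alpha'\tr(X^\#)\cdot1$. This
matrix commutes with $X$, so the flow preserves eigenvectors. Hence
$\mathcal L\Phi_\beta=\Phi_{\mathcal L_0\beta}$ for a real first-order
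operator $\mathcal L_0$ on $\cD$. Its vector field is
\[
2\alpha\,\mathsf w_2+2\alpha'(\lambda_1\lambda_2+\lambda_1\lambda_3
+\lambda_2\lambda_3)\,\mathsf w_0,
\]
where
\[
\mathsf w_0=(1,1,1),\qquad
\mathsf w_2=(\lambda_2\lambda_3,\ \lambda_1\lambda_3,\ \lambda_1\lambda_2).
\]

By Weyl's integration formula, $\mathcal L_0$ is skew for
$\Delta^2\,d\lambda$. By \eqref{eq:measure}, it is skew for
$\Delta^2\,dm_\Psi\,ds$. Regard $dm_\Psi\,ds$ as a generalized function
with respect to $d\lambda$. The two skewness relations say that it is
annihilated by the vector field of $\mathcal L_0$.

It is plainly annihilated by $\mathsf w_0$. Since $\alpha\ne0$, it is
annihilated by $\mathsf w_2$, and therefore by
\[
[\mathsf w_0,\mathsf w_2]
=(\lambda_2+\lambda_3,\ \lambda_1+\lambda_3,\ \lambda_1+\lambda_2).
\]
These three fields have determinant $\pm\Delta(\lambda)\ne0$, and $\cD$
is connected. So $m_\Psi=V(\Psi,\Psi)\,d\nu$ for a constant
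$V(\Psi,\Psi)\ge0$. Polarizing \eqref{eq:limit} in $\Psi$ proves
\eqref{eq:main}.

\emph{Step 4: proof of (i).} Let $\Psi$ be a Hecke--Maass form with
Satake parameters $s_p\in\SL_3(\mathbb C)$. Savin and Woodbury
\cite{SW} show that the spherical Hecke algebras of $G_2$ and
$\mathrm{PGL}_3$ act on the spherical vector of $\Pi_p$ compatibly with
the inclusion $\SL_3(\mathbb C)\subset G_2(\mathbb C)$. So for almost
all $p$, the lift $F_{\Phi,\Psi}$ is a Hecke eigenfunction whose
parameter in the seven-dimensional representation is
$s_p\oplus1\oplus s_p^{-1}$.

If $V(\Psi_1,\Psi_2)\ne0$, then two such lifts are not orthogonal, and
their parameters agree. By the Jacquet--Shalika classification theorem
\cite{JS}, the representations generated by $\Psi_1$ and $\Psi_2$ are
equal or dual to each other. This gives (i).

\emph{Step 5: proof of (ii).} The set $\cU$ is an open cone, so it
contains an element $\gamma_0\in\cO$ that is congruent to $1$ modulo
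$\prod_{p\in S}p$. Choose $\beta$ with $\beta(\lambda(\gamma_0))=1$.
Suppose that $V(\Psi,\Psi)=0$. Then $F_{\Phi_\beta,\Psi}=0$ by
\eqref{eq:measure}.

Take its Fourier coefficient along $N\cap G_2$, at the identity, for
the character obtained by restricting
$\psi_{(1,\gamma_0,\gamma_0^\#,\nr\gamma_0)}$. We get
\[
\int_\X\Psi(x)\sum_\gamma\Phi_\beta(x^{-1}\gamma x)\,dx=0,
\]
where $\gamma$ runs over the elements of $\cO$ with the same
characteristic polynomial as $\gamma_0$. These form finitely many
$\Gamma$-conjugacy classes. Write
$\gamma=g_\gamma\lambda(\gamma_0)g_\gamma^{-1}$ with $g_\gamma\in G$.
Unfold the integral and use \eqref{eq:Phibeta} and
\eqref{eq:reproduce}. The left side becomes the integral of $\Psi$
against a nonzero positive measure on the union of the compact flats
$\Gamma g_\gamma AK\subset\Y$.

This measure does not depend on $\Psi$. It is supported on a set of
dimension two, so it is not a finite linear combination of Hecke--Maass
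forms. Infinitely many of them therefore have nonzero integral against
it, and each nonconstant one has $V(\Psi,\Psi)>0$.
\end{proof}

\end{document}
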